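\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\begin{document}

\title{The Fibered Power Theorem in Positive Characteristic}
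\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in positive characteristic, a high fibered power of a maximally varying family of smooth varieties of general type is of general type. For arbitrary variation, the same holds for the variety that parametrizes fibers with many marked points. This extends the theorems of Caporaso--Harris--Mazur, Hassett and Abramovich to all characteristics. The proof uses neither semistable reduction nor a resolution of the fibered power. It rests on a weak positivity estimate that is uniform over all fibered powers and all divisorial valuations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $k$ is algebraically closed of characteristic $p>0$. Varieties are integral, and a \emph{function field} is a finitely generated extension of $k$.

\medskip

Let $f:X\to B$ be a family of varieties of general type, and let $X^r_B$ be the main component of its $r$-fold fibered power. The total space $X$ may well be rational. Caporaso, Harris and Mazur \cite{CHM97} conjectured that, in characteristic zero, $X^r_B$ nevertheless dominates a positive-dimensional variety of general type once $r$ is large. They proved this for curves, and deduced that Lang's conjecture implies a uniform bound for the number of rational points on curves of fixed genus $g\geq2$ over a number field. The fibered power conjecture was then proved by Hassett \cite{Has96} for surfaces and by Abramovich \cite{Abr97} in general. A version for pairs is due to Ascher and Turchet \cite{AT16}. The central case is that of maximal variation, in which $X^r_B$ itself is of general type.

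These proofs combine the positivity of direct images \cite{Vie83,Kol87}, a good model of the family after a base change, and an analysis of quotients by finite groups. Each ingredient causes trouble in characteristic $p$. The sheaf $f_*\omega_{X/B}$ need not be nef \cite{MB81}, and subadditivity of the Kodaira dimension can fail \cite{CEKZ21}. Resolution of singularities and semistable reduction are not known in general. Finally, the automorphism group scheme of a fiber may act wildly or be non-reduced.

For curves, stable reduction is available in every characteristic. In higher dimension, the closest results we know are those of Patakfalvi \cite{Pat14} and Ejiri \cite{Eji17}. Patakfalvi proved that $f_*\omega_{X/B}^m$ is nef for $m\gg0$ when the fibers are sharply $F$-pure and $\omega_{X/B}$ is relatively ample. Ejiri proved weak positivity when the canonical ring of the geometric generic fiber is finitely generated and Frobenius stable in large degrees. These theorems concern one total space. They do not control the singularities of $X^r_B$ over the degenerate fibers, which impose adjunction conditions that grow with $r$. To our knowledge, the fibered power theorem in characteristic $p$ has been open in every relative dimension at least two.

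In this paper we prove it in all dimensions. Following Luo \cite{Luo87}, we say that a variety is \emph{of general type} if it has a birational system of pluricanonical forms that are regular in codimension one on every normal birational model. This is the usual notion whenever a smooth projective model exists. We write $\Var(f)$ for Viehweg's birational variation (Definition~\ref{def:var}).

\begin{thm}[= Theorem \ref{thm:max'}]\label{thm:max}
Let $f:X\to B$ be a dominant morphism of varieties whose geometric generic fiber is integral, of positive dimension, and birational to a smooth projective variety of general type. If $\Var(f)=\dim B$, then $X^r_B$ is of general type for all $r\gg0$.
\end{thm}

The moduli map may be inseparable here, and the Kodaira--Spencer map may be zero.

For arbitrary variation the statement needs some care. There are unirational surfaces of general type \cite{SK79}, so every variety of dimension at least two dominates one. We must therefore specify the variety that $X^r_B$ dominates. Suppose that the generic fiber $F$ is smooth and projective, and fix a pluricanonical map $F\dashrightarrow\bP^{M}$ that is birational onto its image. Sending $r$ points of a fiber to their projective equivalence class gives a rational map
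\[
\psi_r:X^r_B\dashrightarrow(\bP^{M})^r/\PGL_{M+1}.
\]
Let $W_r$ be the closure of its image. For $r\gg0$ it parametrizes the pluricanonical models of the fibers with $r$ marked points. Let $W_r^\sharp$ be a model of the algebraic closure of $k(W_r)$ in $k(X^r_B)$.

\begin{thm}[= Theorem \ref{thm:general'}]\label{thm:general}
Let $f:X\to B$ be a dominant morphism of varieties whose generic fiber $F$ is smooth, projective, geometrically connected and of general type, of dimension $n\geq1$. Then for all $r\gg0$ the varieties $W_r$ and $W_r^\sharp$ are of general type and have dimension $rn+\Var(f)$. The restriction of $\psi_r$ to $F^r$ is generically finite onto its image.
\end{thm}

The same argument handles wild and infinitesimal quotients. For finite groups in characteristic zero, the next statement goes back to \cite{CHM97,Has96}.

\begin{thm}[= Theorem \ref{thm:quot'}]\label{thm:quot}
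Let $F$ be a smooth projective variety of general type over $k$, of positive dimension, and let $G$ be a finite subgroup scheme of its automorphism group scheme. Then the diagonal quotient $F^r/G$ is of general type for all $r\gg0$.
\end{thm}

All three theorems come from the following form of weak positivity. In it, $w_{/K'}$ is the order of a relative pluricanonical form at a valuation $w$, and $h_\cG(w)$ is the largest pole order at $w$ of an element of $\cG$; see \S\ref{sec:val} and \S\ref{sec:rel}. The constants do not depend on the power $b$ or on $w$, and this is what replaces semistable reduction.

\begin{thm}[= Proposition \ref{prop:stable} and Theorem \ref{thm:wp'}]\label{thm:wp}
Let $K$ be a function field. Let $F$ be a geometrically integral $K$-variety of positive dimension such that $F_{\ov K}$ is birational to a smooth projective variety $Z$ of general type. Then there are a birational linear system $S\subset H^0(Z,mK_Z)$, a finite set $\cG\subset K$ and a constant $c$ with the following property. For every $\epsilon>0$ there is a basis $s_1,\dots,s_N$ of $S$, defined over a finite extension $K'$ of $K$, such that
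\[
w_{/K'}(s_{i_1}\boxtimes\cdots\boxtimes s_{i_b})\geq-(\epsilon b+c)\,h_\cG(w)
\]
for all $b\geq1$, all indices $i_1,\dots,i_b$ and all divisorial valuations $w$ of $K'(F^b)$.
\end{thm}

\noindent\textbf{Sketch of the proofs.}
Multiplying $a$ forms of degree $m$ and applying the trace of the $q$-power Frobenius gives a form of degree $m$ again, where $a=q-(q-1)/m$. We take for $S$ the largest space that this operation reproduces, a variant of Schwede's space $S^0$ \cite{Sch14}. The operation multiplies pole orders by $a/q<1$, up to a rounding error. This contraction is the mechanism of \cite{Pat14,Eji17}. We apply it on all factors of $F^b$ at once, so that the rounding error does not grow with $b$. This gives Theorem~\ref{thm:wp}.

We then use determinants of sections on a fiber product, as in Viehweg's fiber product trick \cite{Vie83} and Koll\'ar's ampleness lemma \cite{Kol90}. The ratios of these determinants are the projective invariants of a block of points, and a large block determines its fiber. We can therefore find relative forms that vanish wherever a block degenerates. Finally, we split the $r$ points into many blocks and let each block in turn serve as the base. In the product of the resulting forms, the vanishing outweighs the poles.

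\section{Preliminaries}

\subsection{Valuations and pluricanonical forms}\label{sec:val}

For a finitely generated separable extension $L/K$, let $\omega_{L/K}$ be the top exterior power of $\Omega_{L/K}$. For a function field $L$ we put $\omega_L=\omega_{L/k}$. If $K\subset L$ is a separable extension of function fields, the wedge product identifies $\omega_L$ with $\omega_K\otimes_K\omega_{L/K}$. Exponents on these spaces denote tensor powers.

\begin{defn}[Divisorial valuations]
A \emph{divisorial valuation} of a function field $L$ is a positive rational multiple $w$ of the order of vanishing along a prime divisor on a normal model of $L$. It is \emph{normalized} if its value group is $\bZ$. Its valuation ring $R$ is a local ring of a smooth $k$-variety, so $\omega_R=\det\Omega_{R/k}$ is a free $R$-submodule of $\omega_L$ of rank one. If $\eta$ is a generator and $\phi\in L$, we put $w(\phi\eta^m)=w(\phi)$.
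\end{defn}

An extension of $w$ to a finite extension of $L$ is divisorial. The restriction of $w$ to a subfield containing $k$ is trivial or divisorial, by Abhyankar's inequality and Zariski's lemma \cite[Lemma 2.45]{KM98}.

\begin{defn}[General type]
A form $\sigma\in\omega_L^m$ is \emph{regular} if $w(\sigma)\geq0$ for every divisorial valuation $w$ of $L$. The ratios of regular forms of equal degree $m\geq 0$ form a subfield $Q(L)\subset L$. We say that $L$, or any model of $L$, is \emph{of general type} if $Q(L)=L$.
\end{defn}

Finitely many ratios have a common denominator, so this agrees with the definition in the introduction. If $Z$ is a smooth projective model of $L$, the regular forms of degree $m$ are the elements of $H^0(Z,mK_Z)$.

\begin{lemma}\label{lem:Q}
The field $Q(L)$ is algebraically closed in $L$ and stable under all $k$-automorphisms of $L$.
\end{lemma}

\begin{proof}
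Stability is clear. If $\phi\in L$ is algebraic over $Q(L)$, then $\sigma_0\phi^d+\sigma_1\phi^{d-1}+\cdots+\sigma_d=0$ for some regular forms $\sigma_i$ of equal degree with $\sigma_0\neq0$. Thus $\sigma_0\phi$ satisfies a monic equation whose coefficients are regular forms. Hence it is regular, and $\phi\in Q(L)$.
\end{proof}

For a finite set $\cG$ of elements of a field and a real valuation $w$ of that field, trivial on $k$, we put
\[
h_\cG(w)=\max\{-w(\phi)\mid\phi\in\cG\cup\{1\}\}.
\]
We will use the following fact twice. If $\phi$ is a root of a monic polynomial whose coefficients have valuation at least $-\beta$, where $\beta\geq0$, then $w(\phi)\geq-\beta$.

\begin{lemma}\label{lem:dominate}
Let $\cG$ and $\cY$ be finite subsets of an extension of $k$, with $\cG$ algebraic over $k(\cY)$. Then there are $0\neq g\in k[\cY]$ and an integer $e\geq1$ such that
\[
h_\cG(w)\leq w(g)+e\,h_\cY(w)
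\]
for every real valuation $w$ of $k(\cG,\cY)$ that is trivial on $k$.
\end{lemma}

\begin{proof}
Choose $g\neq 0$ such that $g\phi$ is integral over $k[\cY]$ for all $\phi\in\cG\cup\{1\}$. Let $e$ bound the degrees, as polynomials in $\cY$, of the coefficients of the integral equations. Then $w(g\phi)\geq-e\,h_\cY(w)$ for all these $\phi$.
\end{proof}

\subsection{Relative forms and base change}\label{sec:rel}

Let $K$ be a function field, $Y$ a geometrically integral $K$-variety, and $L=K(Y)$.

\begin{defn}[Relative order]
Let $w$ be a divisorial valuation of $L$ with valuation ring $R$, and put $O=R\cap K$. Then $O$ is a field or a discrete valuation ring, and it is a local ring of a smooth $k$-variety. Let $\theta_O$ generate $\omega_O$. The \emph{relative order} of $\sigma\in\omega_{L/K}^m$ is
\[
w_{/K}(\sigma)=w(\theta_O^m\otimes\sigma).
\]
\end{defn}

The relative order is additive on products and satisfies the ultrametric inequality. We may take $\theta_O=dt_1\wedge\cdots\wedge dt_d$ with $t_i\in O$. It follows that
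\begin{equation}\label{eq:dz}
w_{/K}(dz_1\wedge\cdots\wedge dz_{\dim Y})\geq0\qquad\text{whenever all }w(z_i)\geq0.
\end{equation}

Let $K'/K$ be a finite extension of degree $\kappa$, not necessarily separable, and let $L'=K'(Y)=L\otimes_KK'$. Then $\omega_{L'/K'}=\omega_{L/K}\otimes_LL'$. We define the \emph{norm} $\Nm:\omega_{L'/K'}^m\to\omega_{L/K}^{m\kappa}$ by
\[
\Nm(\phi\eta^m)=\Nm_{L'/L}(\phi)\,\eta^{m\kappa},\qquad\phi\in L',\quad0\neq\eta\in\omega_{L/K}.
\]
The next lemma is a valuative form of Viehweg's base change inclusion \cite{Vie83}.

\begin{lemma}\label{lem:norm}
Let $w$ be a divisorial valuation of $L$, and let $\xi\in\omega_{L'/K'}^m$. If $w'_{/K'}(\xi)\geq\beta$ for every extension $w'$ of $w$ to $L'$, then $w_{/K}(\Nm\xi)\geq\kappa\beta$.
\end{lemma}

\begin{proof}
Choose $\eta\in\omega_{L/K}$ with $w_{/K}(\eta)=0$. We claim that $w'_{/K'}(\eta)\leq0$ for every $w'$.

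Let $R'$ be the valuation ring of $w'$ and $O'=R'\cap K'$. The rings $R$ and $O'$ are torsion free, hence flat, over $O$. So the maps $O\to R$ and $O\to O'$ are induced by flat morphisms $U\to T$ and $T'\to T$ of smooth $k$-varieties, the second of which is quasi-finite. The scheme $U'=U\times_TT'$ is integral, being flat over $T'$ with integral generic fiber. The morphism $U\to T$ is a flat local complete intersection and is generically smooth. The relative canonical sheaf of such a morphism is compatible with base change and composition \cite[\S6.4]{Liu02}. Thus $U'$ is Gorenstein and, omitting pullbacks,
\[
\omega_{U'}=\omega_{T'}\otimes\omega_U\otimes\omega_T^{-1}
\]
as subsheaves of the constant sheaf $\omega_{L'}=\omega_{K'}\otimes_K\omega_{L/K}$. In particular $\theta_{O'}\otimes\eta$ generates $\omega_{U'}$ at the center of $w'$.

This center lies over the center of $w$, so it has codimension one. Hence $R'$ is a local ring of the normalization $\pi:\widetilde U\to U'$. Duality for $\pi$ gives $\pi_*\omega_{\widetilde U}\subset\omega_{U'}$ inside $\omega_{L'}$ (see \cite[\S2]{Rei94}). Therefore $\omega_{R'}\subset R'\cdot(\theta_{O'}\otimes\eta)$, which is the claim.

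Write $\xi=\phi\eta^m$. By the claim, $w'(\phi)\geq\beta$ for all $w'$. The norm of $\phi$ is a product of $\kappa$ conjugates of $\phi$, counted with multiplicity. So $w_{/K}(\Nm\xi)=w(\Nm_{L'/L}\phi)\geq\kappa\beta$.
\end{proof}

\subsection{The Cartier operator}\label{sec:cartier}

We refer to \cite[\S1.3]{BK05} for the basic facts. Let $q>1$ be a power of $p$. On a smooth variety $Z$ over a perfect field, the trace of the $q$-power Frobenius is a surjective map of sheaves $C:\omega_Z\to\omega_Z$. It is additive and satisfies $C(\phi^q\sigma)=\phi\,C(\sigma)$. If $z=(z_1,\dots,z_n)$ is a separating transcendence basis and $dz=dz_1\wedge\cdots\wedge dz_n$, it acts on rational forms by
\begin{equation}\label{eq:cartier}
C\Bigl(\sum_j\phi_j^q\,z^j\,dz\Bigr)=\phi_{\mathbf{q-1}}\,dz.
\end{equation}
Here $j$ runs over $\{0,\dots,q-1\}^n$, and $\mathbf{q-1}=(q-1,\dots,q-1)$. Twisting by a divisor $A$ gives $C:\cO_Z(K_Z+qA)\to\cO_Z(K_Z+A)$. In particular, the rule $C(\sigma\otimes\alpha^q)=C(\sigma)\otimes\alpha$ defines a map
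\[
C:\omega_Z^{q(m-1)+1}\to\omega_Z^m.
\]

If $\sigma_1,\dots,\sigma_b$ are pluricanonical forms of equal degree on $Z$, their exterior product $\sigma_1\boxtimes\cdots\boxtimes\sigma_b$ is a form of that degree on $Z^b$. By \eqref{eq:cartier},
\begin{equation}\label{eq:product}
C(\sigma_1\boxtimes\cdots\boxtimes\sigma_b)=C(\sigma_1)\boxtimes\cdots\boxtimes C(\sigma_b).
\end{equation}

Now let $K$, $Y$ and $L$ be as in \S\ref{sec:rel}, and write $C_Y$ for the Cartier operator of $\ov K(Y)$ over $\ov K$.

\begin{lemma}\label{lem:cartier}
Let $P\in\omega_{L/K}^{q(m-1)+1}$ and $s=C_Y(P)$. Then $s$ is defined over $K^{1/q}$. If $s$ is defined over $K$, then
\[
w_{/K}(s)\geq\bigl\lfloor w_{/K}(P)/q\bigr\rfloor
\]
for every normalized divisorial valuation $w$ of $L$.
\end{lemma}

\begin{proof}
Let $t$ and $z$ be separating transcendence bases of $K/k$ and $L/K$. Then $(t,z)$ is one of $L/k$, so we can write
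\[
P=\sum_{i,j}\phi_{ij}^q\,t^iz^j\,(dz)^{q(m-1)+1},\qquad\phi_{ij}\in L,
\]
with all entries of $i$ and $j$ between $0$ and $q-1$. By \eqref{eq:cartier},
\[
s=\sum_i\phi_{i,\mathbf{q-1}}\,t^{i/q}\,(dz)^m.
\]
This proves the first assertion. The elements $t^{i/q}$ are linearly independent over $K$, hence over $L$. So if $s$ is defined over $K$, then $s=\phi_{0,\mathbf{q-1}}(dz)^m$. Formula \eqref{eq:cartier} for the Cartier operator $C$ of $L$ over $k$ now gives
\[
(dt)^m\otimes s=C(\Pi),\qquad\text{where }\Pi=t^{\mathbf{q-1}}(dt)^{q(m-1)+1}\otimes P.
\]
Given $w$, choose the $t_i$ in $O$ with $dt=\theta_O$. Then $w(\Pi)\geq w_{/K}(P)$. Let $\varpi$ be a uniformizer of $w$ and $\lambda=\lfloor w_{/K}(P)/q\rfloor$. The form $\varpi^{-q\lambda}\Pi$ has no pole at $w$, so neither does its image $\varpi^{-\lambda}C(\Pi)$.
\end{proof}

\subsection{Variation and configurations of points}\label{sec:config}

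We call a variety $F$ over a field $K$ \emph{admissible} if it is geometrically integral of positive dimension and $F_{\ov K}$ is birational to a smooth projective variety $Z$ of general type. The spaces $H^0(Z,mK_Z)$ depend only on the function field $\ov K(F)$.

\begin{lemma}\label{lem:descend}
Let $\Omega_0\subset\Omega$ be algebraically closed fields and $F_0$ a variety over $\Omega_0$. If $F_0\otimes\Omega$ is admissible, then so is $F_0$.
\end{lemma}

\begin{proof}
Spread out a smooth projective model of $F_0\otimes\Omega$, together with the birational map, over a variety over $\Omega_0$. The fiber over a general closed point is a smooth projective model of $F_0$. It is of general type, because plurigenera of smooth projective varieties are invariant under birational maps and field extensions.
\end{proof}

For the rest of this subsection, $F$ is an admissible variety of dimension $n$ over a function field $K$.

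\begin{defn}[Variation]\label{def:var}
The \emph{variation} $\Var(F)$ is the least transcendence degree over $k$ of an algebraically closed field $k\subset K_1\subset\ov K$ such that $F_{\ov K}$ is birational to $F_1\otimes\ov K$ for some $K_1$-variety $F_1$. The variation of a family is that of its generic fiber.

We fix $K_1$, $F_1$ and a birational map that realize the minimum. By Lemma~\ref{lem:descend} we may take $F_1$ smooth and projective. We put
\[
M_r=K_1(F_1^r)\subset\ov K(F^r).
\]
This field has transcendence degree $rn+\Var(F)$ over $k$.
\end{defn}

Let $V$ be an $N$-dimensional space of pluricanonical forms that maps $F_{\ov K}$ birationally onto a variety $Y\subset\bP^{N-1}_{\ov K}$. Let $r\geq N+2$. If $x=(x_1,\dots,x_r)$ is a tuple of points of $Y$, any $N$ of which are linearly independent, let $\gamma_x\in\PGL_N$ be the element that sends $x_1,\dots,x_{N+1}$ to the standard projective frame.

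\begin{defn}[Configuration field]
Let $x$ be the generic point of $Y^r$. The \emph{configuration field} $\Gamma_r(V)\subset\ov K(F^r)$ is generated over $k$ by the ratios of the coordinates of the points $\gamma_xx_j$, for $N+2\leq j\leq r$.
\end{defn}

This field does not depend on the basis of $V$. It is stable under the symmetric group $\fS_r$, since the passage to the frame given by any other $N+1$ of the points is defined over $\Gamma_r(V)$. If $V$ is defined over $K$, then $\Gamma_r(V)\subset K(F^r)$. For a complete pluricanonical system, it is the function field of the variety $W_r$ of the introduction.

\begin{lemma}\label{lem:config}
For all $r\gg0$ the following hold.
\begin{enumerate}
\item For the generic point $x$ of $Y^r$, the variety $\gamma_xY$ is defined over $\Gamma_r(V)$.
\item The rational map $\psi:x\mapsto(\gamma_xx_j)_j$ on $Y^r$ is generically finite onto its image.
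\item If $V$ comes from a subspace of $H^0(F_1,mK_{F_1})$, then $M_r$ is an algebraic extension of $\Gamma_r(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Choose $d_0$ such that the space $I$ of forms of degree $d_0$ vanishing on $Y$ cuts out $Y$ as a scheme. For $r\gg0$ there is a dense open set $U\subset Y^r$ of tuples $x$ in general linear position such that every form of degree $d_0$ vanishing at all the $x_j$ lies in $I$. For $x\in U$, the degree $d_0$ equations of $\gamma_xY$ are the solutions of the linear conditions imposed by the points $\gamma_xx_j$. So $\gamma_xY$ is defined over the field generated over $k$ by these points.

(2). If $x,x'\in U(\ov K)$ and $\psi(x)=\psi(x')$, then $\gamma_xY=\gamma_{x'}Y$. So $x'$ lies in the orbit of $x$ under the stabilizer of $Y$ in $\PGL_N(\ov K)$. This stabilizer acts faithfully on $Y$, which contains a projective frame. A variety with a faithful action of a linear algebraic group of positive dimension is birationally ruled \cite{Mat63}, and then it has no nonzero regular pluricanonical form of positive degree. Hence the stabilizer is finite.

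(3). The hypothesis gives $\Gamma_r(V)\subset M_r$. Let $W$ be the $k$-subvariety of $(\bP_k^{N-1})^{r-N-1}$ whose generic point is the image under $\psi$ of the generic point of $Y^r$. Then $k(W)=\Gamma_r(V)$, and we must show that $\dim W\geq rn+\Var(F)$.

By (2), there are $rn$ elements of $k(W)$ that are algebraically independent over $\ov K$ in $\ov K(F^r)$. After shrinking $W$ and $U$, they define a flat morphism $\pi:W\to\bA^{rn}_k$ such that $\pi\circ\psi:U\to\bA^{rn}_{\ov K}$ is dominant. Since $k$ is infinite, the image of $\pi\circ\psi$ contains a $k$-point. Let $x\in U(\ov K)$ lie over this point. Then $\psi(x)$ is a $\ov K$-point of a closed fiber of $\pi$. So it generates a field of transcendence degree at most $\dim W-rn$ over $k$. By the proof of (1), the birational model $\gamma_xY$ of $F_{\ov K}$ is defined over that field. Hence $\Var(F)\leq\dim W-rn$.
\end{proof}

\section{Weak Positivity on Fibered Powers}

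Let $Z$ be a smooth projective variety of general type over an algebraically closed field of characteristic $p$. Let $m\geq2$ be prime to $p$, let $q>1$ be a power of $p$ with $q\equiv1\pmod m$, and put
\[
a=q-\frac{q-1}{m}.
\]
Then $q/2<a<q$ and $ma=q(m-1)+1$. For a subspace $V\subset H^0(Z,mK_Z)$, let $V^a$ be the span of the products of $a$ elements of $V$, and put
\[
\Phi(V)=C(V^a)\subset H^0(Z,mK_Z).
\]
This is a linear subspace because the ground field is perfect, and $\Phi$ preserves inclusions.

\begin{defn}[Stable forms]
The decreasing sequence $\Phi^j(H^0(Z,mK_Z))$ is eventually constant. We call its limit $S=S_{m,q}$ the space of \emph{stable forms}.
\end{defn}

Thus $\Phi(S)=S$, and $S$ contains every subspace $V$ with $V\subset\Phi(V)$. The space $S$ depends only on $m$, $q$ and the function field of $Z$. Its formation commutes with extensions of the algebraically closed ground field.

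\begin{prop}\label{prop:stable}
There are $m$ and $q$ as above such that $S_{m,q}$ maps $Z$ birationally onto its image.
\end{prop}

\begin{proof}
Let $\cB$ be the kernel of the trace $\mathrm{Fr}_*\omega_Z\to\omega_Z$ of the $p$-power Frobenius. By Serre vanishing, there is an ample divisor $A$ such that $K_Z+A$ is very ample and $H^1(Z,\cB(jA))=0$ for all $j\geq1$. Then each trace map
\[
H^0(Z,K_Z+p^{i+1}A)\to H^0(Z,K_Z+p^iA),\qquad i\geq0,
\]
is surjective. Hence $C:H^0(Z,K_Z+qA)\to H^0(Z,K_Z+A)$ is surjective for every $q$.

Since $K_Z$ is big, we can choose $m\geq2$ prime to $p$ and $0\neq u\in H^0(Z,(m-1)K_Z-A)$. Put
\[
V=u\cdot H^0(Z,K_Z+A)\subset H^0(Z,mK_Z).
\]
Choose $q\equiv1\pmod m$ so large that $\operatorname{Sym}^aH^0(Z,K_Z+A)\to H^0(Z,a(K_Z+A))$ is surjective. Then $V^a=u^a\cdot H^0(Z,a(K_Z+A))$.

Every element of $V$ has the form
\[
u\,C(\zeta)=C(u^q\zeta)=C(u^a\cdot u^{q-a}\zeta),\qquad\zeta\in H^0(Z,K_Z+qA).
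\]
Since $1+(q-a)(m-1)=a$, the product $u^{q-a}\zeta$ is a section of $a(K_Z+A)$. Hence $V\subset\Phi(V)$, and so $V\subset S$. The ratios of elements of $V$ already generate the function field of $Z$.
\end{proof}

\begin{thm}\label{thm:wp'}
Let $F$ be an admissible variety over a function field $K$. Let $S=S_{m,q}$ be the space of stable forms of $\ov K(F)$, and put $c=q/(q-a)$. Then there is a finite set $\cG\subset K$ with the following property. For every $\epsilon>0$ there is a basis $s_1,\dots,s_N$ of $S$, defined over a finite extension $K'$ of $K$, such that
\begin{equation}\label{eq:wp}
w_{/K'}(s_{i_1}\boxtimes\cdots\boxtimes s_{i_b})\geq-(\epsilon b+c)\,h_\cG(w)
\end{equation}
for all $b\geq1$, all indices $i_1,\dots,i_b$ and all divisorial valuations $w$ of $K'(F^b)$.
\end{thm}

\begin{proof}
\textit{Step 1.} We begin with a crude bound for an arbitrary basis $\Sigma_0$ of $S$.

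Choose a finite extension $K_0/K$ such that $F_{K_0}$ has a smooth projective model $Z$ and $\Sigma_0\subset H^0(Z,mK_Z)$. Embed $Z$ in a projective space. On each standard affine chart, with coordinates $z_1,z_2,\dots$, the sheaf $\omega_Z$ is generated by the forms $dz_I=dz_{i_1}\wedge\cdots\wedge dz_{i_n}$. So on that chart each element of $\Sigma_0$ is a finite sum of terms
\[
\phi(z)\,dz_{I_1}\otimes\cdots\otimes dz_{I_m},
\]
where $\phi$ is a polynomial over $K_0$. Fix these expressions, and let $\cG_0\subset K_0$ be the set of coefficients of all the polynomials that occur. Let $\cG\subset K$ consist of the coefficients of the minimal polynomials over $K$ of the elements of $\cG_0$. Then $h_{\cG_0}\leq h_\cG$.

Let $K'/K_0$ be any finite extension and $w$ a divisorial valuation of $K'(F^b)$. On each of the $b$ factors, choose a chart all of whose coordinates have nonnegative valuation. Expanding in these charts and using \eqref{eq:dz}, we get
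\begin{equation}\label{eq:crude}
w_{/K'}(\sigma_1\boxtimes\cdots\boxtimes\sigma_b)\geq-b\,h_\cG(w)\qquad\text{for all }\sigma_1,\dots,\sigma_b\in\Sigma_0.
\end{equation}

\textit{Step 2.} We now improve the generators. Define finite sets $\Sigma_j$ recursively by
\[
\Sigma_{j+1}=\{C_F(\sigma_1\cdots\sigma_a)\mid\sigma_1,\dots,\sigma_a\in\Sigma_j\}.
\]
Since $\Phi(S)=S$ and $C_F$ is semilinear, each $\Sigma_j$ spans $S$ over $\ov K$. By Lemma~\ref{lem:cartier}, its elements are defined over $K_0^{1/q^j}$.

Given $\epsilon$, choose $j_0$ with $(a/q)^{j_0}\leq\epsilon$, and put $K'=K_0^{1/q^{j_0}}$. This is a finite extension of $K$. Fix $b$ and a divisorial valuation $w$ of $K'(F^b)$. Both sides of \eqref{eq:wp} scale with $w$, so we may assume that $w$ is normalized. Then $h=h_\cG(w)$ is a nonnegative integer. Put $\beta_0=b$ and $\beta_{j+1}=(a/q)\beta_j+1$. We claim that for $0\leq j\leq j_0$,
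\begin{equation}\label{eq:induction}
w_{/K'}(\sigma_1\boxtimes\cdots\boxtimes\sigma_b)\geq-\beta_jh\qquad\text{for all }\sigma_1,\dots,\sigma_b\in\Sigma_j.
\end{equation}

For $j=0$ this is \eqref{eq:crude}. Suppose that it holds for some $j<j_0$, and let $\sigma_i=C_F(\sigma_{i1}\cdots\sigma_{ia})$ with all $\sigma_{i\lambda}\in\Sigma_j$. By \eqref{eq:product},
\[
\sigma_1\boxtimes\cdots\boxtimes\sigma_b=C_{F^b}(P),\qquad P=\prod_{\lambda=1}^a(\sigma_{1\lambda}\boxtimes\cdots\boxtimes\sigma_{b\lambda}).
\]
Both $P$ and $C_{F^b}(P)$ are defined over $K'$, and $w_{/K'}(P)\geq-a\beta_jh$. Lemma~\ref{lem:cartier} gives
\[
w_{/K'}(\sigma_1\boxtimes\cdots\boxtimes\sigma_b)\geq\lfloor-(a/q)\beta_jh\rfloor.
\]
The right side is $0$ if $h=0$. If $h\geq1$, it is at least $-(a/q)\beta_jh-h$. In both cases it is at least $-\beta_{j+1}h$, which proves \eqref{eq:induction}.

Finally, $\beta_{j_0}\leq(a/q)^{j_0}b+q/(q-a)\leq\epsilon b+c$. So any basis of $S$ contained in $\Sigma_{j_0}$ satisfies \eqref{eq:wp}.
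\end{proof}

\section{Pluricanonical Forms on Fibered Powers and Their Quotients}

We treat Theorems~\ref{thm:max}, \ref{thm:general} and~\ref{thm:quot} together. In each case the variety in question is itself a fibered power over any sufficiently large subset of its marked points.

\begin{setup}\label{setup}
Let $F$ be an admissible variety over a function field $K$, and put $L_r=K(F^r)$. We embed $L_r$ in $L_{r+1}$ using the first $r$ factors. Suppose that we are given subfields $k\subset E_r\subset L_r$ for all $r\geq r_0$, with the following properties.
\begin{enumerate}
\item[(a)] $E_r$ is stable under $\fS_r$.
\item[(b)] There are a geometrically integral variety $F'$ over $E_{r_0}$ and a birational map $F'\otimes L_{r_0}\dashrightarrow F\otimes L_{r_0}$ such that, for all $r\geq r_0$,
\[
E_r=E_{r_0}(F'^{\,r-r_0})\quad\text{inside}\quad L_r=L_{r_0}(F'^{\,r-r_0}).
\]
\item[(c)] $E_r$ and $M_r$ have the same algebraic closure in $\ov K(F^r)$.
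\end{enumerate}
\end{setup}

These properties persist when $r_0$ is increased and $F'$ is replaced by its base change. By Lemma~\ref{lem:descend}, $F'$ is admissible.

\begin{thm}\label{thm:main}
In Set-up~\ref{setup}, the field $E_r$ is of general type for all $r\gg0$.
\end{thm}

\begin{proof}
Choose $m$ and $q$ as in Proposition~\ref{prop:stable}. Let $S$ be the space of stable forms of $\ov K(F)$, and let $N=\dim S$. Since $S$ comes from $F_1$, Lemma~\ref{lem:config}(3) applies to it. Fix $\rho\geq\max\{r_0,N+2\}$ such that $M_\rho$ is algebraic over $\Gamma_\rho(S)$. Put $E=E_\rho$, and regard $F'$ as a variety over $E$. By (c), every element of $E$ is algebraic over $\Gamma_\rho(S)$.

\textit{Step 1.} We express the generators of $\Gamma_\rho(S)$ by determinants.

Let $s_1,\dots,s_N$ be a basis of $S$, possibly over an extension of $\ov K$. For $I\subset\{1,\dots,\rho\}$ with $|I|=N$, put $[I]=\det(s_i(x_j))_{1\leq i\leq N,\,j\in I}$, and let
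\[
\mu_0=\prod_{|I|=N}[I].
\]
Each index lies in $l=\binom{\rho-1}{N-1}$ of the sets $I$. So $\mu_0$ is a nonzero relative pluricanonical form of degree $ml$ on $F^\rho$.

Let $I_\lambda^j$ be the set obtained from $\{1,\dots,N\}$ by replacing $\lambda$ with $j$. By Cramer's rule, the ratio of the $\lambda$-th to the $\lambda'$-th coordinate of $\gamma_xx_j$ is
\[
\pm\frac{[I_\lambda^j]\,[I_{\lambda'}^{N+1}]}{[I_{\lambda'}^j]\,[I_\lambda^{N+1}]}.
\]
Let $\cY=\{y_0=1,y_1,y_2,\dots\}$ consist of $1$ and these ratios. Then $k(\cY)=\Gamma_\rho(S)$, and the functions $y_\alpha$ do not depend on the basis. Each denominator above is a product of two distinct factors of $\mu_0$. Hence $\mu_\alpha=y_\alpha\mu_0$ is, up to sign, a product of determinants in which each index occurs $l$ times. Expanding the determinants gives:
\begin{equation}\label{eq:mu}
\text{each $\mu_\alpha$ is a $\bZ$-linear combination of products of $l$ forms $s_{i_1}\boxtimes\cdots\boxtimes s_{i_\rho}$.}
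\end{equation}

\textit{Step 2.} We fix the constants, in an order that makes them independent of $r$.

Apply Theorem~\ref{thm:wp'} to $F'$ over $E$, with the same $m$ and $q$. This gives a finite set $\cG\subset E$. Enlarging $\cG$ only weakens \eqref{eq:wp}. So we may assume that $\cG$ generates $E$ over $k$ and contains a separating transcendence basis $t_1,\dots,t_d$. Put $\theta=dt_1\wedge\cdots\wedge dt_d\in\omega_E$.

The set $\cG$ is algebraic over $k(\cY)$. Choose $g\in k[\cY]$ and $e$ as in Lemma~\ref{lem:dominate}, and put
\[
\nu=mle,\qquad\epsilon=\frac1{2el\rho},\qquad c'=elc+2d\nu.
\]
For this $\epsilon$, Theorem~\ref{thm:wp'} gives a finite extension $E'/E$ and a basis $s_1,\dots,s_N$ of the stable forms of $F'$, defined over $E'$, that satisfies \eqref{eq:wp}. Let $\kappa=[E':E]$.

From now on the forms $\mu_\alpha$ are built from this basis. Over an algebraic closure of $L_\rho$, the birational map in (b) identifies the stable forms of $F'$ with those of $F$. So the ratios $\mu_\alpha/\mu_0$ are still the functions $y_\alpha$.

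\textit{Step 3.} We construct a form whose poles come from the first $\rho$ points only.

Write $r=(J+1)\rho+r'$ with $J\geq1$ and $0\leq r'<\rho$. Divide the first $(J+1)\rho$ indices into consecutive blocks of length $\rho$, numbered $0,\dots,J$. A superscript $(i)$ denotes pullback by the projection to the $i$-th block. By (a), the sets $\cG^{(i)}$ lie in $E_r$. For a divisorial valuation $w$ of $E_r$, put
\[
h_i=h_{\cG^{(i)}}(w),\qquad0\leq i\leq J.
\]

Let $b=r-\rho$, so that $b\leq(J+1)\rho$. By (b), $E_r=E(F'^{\,b})$, where the base field $E$ belongs to block $0$. Consider the nonzero relative form of degree $\nu$ on $F'^{\,b}\otimes E'$ given by
\[
\xi=\Bigl(\prod_{i=1}^Jg^{(i)}\Bigr)\cdot\bigl(\mu_0^{\boxtimes J}\boxtimes(s_1^l)^{\boxtimes r'}\bigr)^e.
\]
Let $w'$ be an extension of $w$ to $E'(F'^{\,b})$. For $1\leq i\leq J$, choose $\alpha_i$ with $-w'(y_{\alpha_i}^{(i)})=h_{\cY^{(i)}}(w')$. By \eqref{eq:mu} and \eqref{eq:wp},
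\[
w'_{/E'}\bigl(\mu_{\alpha_1}\boxtimes\cdots\boxtimes\mu_{\alpha_J}\boxtimes(s_1^l)^{\boxtimes r'}\bigr)\geq-l(\epsilon b+c)h_0.
\]
We now use $\mu_0=\mu_{\alpha_i}/y_{\alpha_i}$ and Lemma~\ref{lem:dominate} on each block:
\begin{align*}
w'_{/E'}(\xi)&\geq\sum_{i=1}^J\bigl(w'(g^{(i)})+e\,h_{\cY^{(i)}}(w')\bigr)-el(\epsilon b+c)h_0\\
&\geq\sum_{i=1}^Jh_i-\Bigl(\frac{J+1}2+elc\Bigr)h_0.
\end{align*}
The last expression depends only on $w$. By Lemma~\ref{lem:norm}, $w_{/E}(\Nm\xi)$ is at least $\kappa$ times this expression.

Next, let $O$ be the valuation ring of $w|_E$. If $w(t_i)<0$, we write $dt_i=-t_i^2\,d(1/t_i)$. This shows that $w(\theta/\theta_O)\geq-2dh_0$. Therefore the nonzero form
\[
\sigma_0=\theta^{\nu\kappa}\otimes\Nm\xi\in\omega_{E_r}^{\nu\kappa}
\]
satisfies
\begin{equation}\label{eq:sigma0}
w(\sigma_0)\geq\kappa\Bigl(\sum_{i\neq0}h_i-\Bigl(\frac{J+1}2+c'\Bigr)h_0\Bigr)
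\end{equation}
for every divisorial valuation $w$ of $E_r$.

\textit{Step 4.} We symmetrize over the blocks and conclude.

By (a), exchanging the blocks $0$ and $j$ is an automorphism of $E_r$. Let $\sigma_j$ be the image of $\sigma_0$ under it. Then $\sigma_j$ satisfies \eqref{eq:sigma0} with $j$ in place of $0$. Adding these $J+1$ inequalities, we find that $\sigma=\sigma_0\sigma_1\cdots\sigma_J$ satisfies
\[
w(\sigma)\geq\kappa\Bigl(\frac{J-1}2-c'\Bigr)\sum_{i=0}^Jh_i.
\]
Suppose that $r$ is so large that $J\geq2c'+3$. Then $w(\sigma)\geq h_0$ for every $w$. So $\sigma$ is regular, and so is $\phi\sigma$ for every $\phi\in\cG$. Hence $E\subset Q(E_r)$.

By Lemma~\ref{lem:Q} and (a), the field $Q(E_r)$ contains all $\fS_r$-translates of $E$. The $\fS_r$-translates of $M_\rho$ generate $M_r$. So, by (c), $E_r$ is algebraic over the field generated by the translates of $E$. Lemma~\ref{lem:Q} now gives $Q(E_r)=E_r$.
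\end{proof}

\begin{thm}\label{thm:max'}
Let $f:X\to B$ be a dominant morphism of varieties with admissible generic fiber $F$. If $\Var(f)=\dim B$, then $X^r_B$ is of general type for all $r\gg0$.
\end{thm}

\begin{proof}
Take $K=k(B)$ and $E_r=L_r=k(X^r_B)$. Properties (a) and (b) of Set-up~\ref{setup} are clear. Since $K_1=\ov K$, we have $M_r=\ov K(F^r)$, which gives (c). Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{thm}\label{thm:general'}
Let $f:X\to B$ be a dominant morphism of varieties whose generic fiber $F$ is smooth, projective, geometrically connected and of general type, of dimension $n\geq1$. Then for all $r\gg0$ the varieties $W_r$ and $W_r^\sharp$ are of general type and have dimension $rn+\Var(f)$. The restriction of $\psi_r$ to $F^r$ is generically finite onto its image.
\end{thm}

\begin{proof}
Let $K=k(B)$. Let $V$ be the complete pluricanonical system that defines $\psi_r$, and let $Y$ be the image of $F$ under it. Put $E_r=\Gamma_r(V)=k(W_r)$, and choose $r_0$ such that Lemma~\ref{lem:config} holds for all $r\geq r_0$. The space $V$ is defined over $K$, and over $\ov K$ it comes from $F_1$. So parts (2) and (3) of that lemma give the generic finiteness, the dimension, and property (c). Property (a) was noted in \S\ref{sec:config}.

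By Lemma~\ref{lem:config}(1), the variety $\gamma_xY$ over $L_{r_0}$ descends to a variety $F'$ over $E_{r_0}$. The field $E_r$ is generated over $E_{r_0}$ by the points $\gamma_xx_j$ with $j>r_0$, and these form the generic point of $F'^{\,r-r_0}$. This is (b). By Theorem~\ref{thm:main}, $W_r$ is of general type for $r\gg0$.

Now let $E_r^\sharp$ be the algebraic closure of $E_r$ in $L_r$. Properties (a) and (c) pass to $E_r^\sharp$. For (b), put $H=E_{r_0}^\sharp(F'^{\,r-r_0})$. This field is algebraic over $E_r$, so it suffices to show that it is algebraically closed in $L_r$. Let $T$ be a normal projective model of $L_{r_0}$ over $E_{r_0}^\sharp$. Then $H^0(T,\cO_T)=E_{r_0}^\sharp$. Since $H/E_{r_0}^\sharp$ is a regular extension, $T_H$ is integral and normal. Its function field is $L_r$, and $H^0(T_H,\cO_{T_H})=H$. Hence $H$ is algebraically closed in $L_r$, and Theorem~\ref{thm:main} applies to $E_r^\sharp=k(W_r^\sharp)$.
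\end{proof}

\begin{thm}\label{thm:quot'}
Let $F$ be a smooth projective variety of general type over $k$, of positive dimension, and let $G$ be a finite subgroup scheme of its automorphism group scheme. Then $F^r/G$ is of general type for all $r\gg0$.
\end{thm}

\begin{proof}
Take $K=k$ and $E_r=k(F^r/G)$. Property (a) is clear, and (c) holds because $M_r=L_r$ is finite over $E_r$.

The intersection of the scheme-theoretic stabilizers of all closed points of $F$ acts trivially on $F$, since $F$ is reduced. So this intersection is trivial. As $G$ is finite, finitely many points $x_1,\dots,x_{r_0}$ already have trivial common stabilizer. By semicontinuity, $G$ acts freely on a dense open subset of $F^{r_0}$. Thus $\Spec L_{r_0}\to\Spec E_{r_0}$ is a $G$-torsor. Let $F'=(F\times\Spec L_{r_0})/G$ be the twist of $F$ by this torsor. Twisting commutes with products, so
\[
F'^{\,r-r_0}=(F^{r-r_0}\times\Spec L_{r_0})/G.
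\]
The right side has function field $E_r$. This is (b), and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rem}
The only resolution that we assume is a smooth model of the geometric generic fiber. In relative dimension at most three it always exists \cite{CP09}. In that range, Theorem~\ref{thm:max} therefore holds for every maximally varying family whose geometric generic fiber is integral, of positive dimension and of general type.

The results above are geometric. Lang's conjecture fails as stated in characteristic $p$, as do some analogues of the uniformity statements that it implies \cite{AV96}. We make no claim about uniform bounds for rational points.
\end{rem}

\end{document}
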